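\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Large moduli with large prime factors]{Primes in arithmetic progressions to large moduli with large prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

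\begin{abstract}
Zhang and Polymath showed that the primes are equidistributed on average over smooth moduli of size $x^{1/2+\delta}$, and Polymath's estimate is uniform in the integer defining the residue class. We prove this estimate for moduli with prime factors almost as large as $x^{2/5}$. As $\delta\to0$, the proportion of all moduli covered tends to $1-\log(5/4)=0.776\ldots$. More generally, the residue class is arbitrary except that it may not vary with one prime factor of the modulus, which can be barely larger than $x^{\delta}$. The proof rests on a new Type II estimate, in which the factor of the modulus held fixed in the dispersion method can be almost as small as $x^{1/4}$.
\end{abstract}

\maketitle
\tableofcontents
\parskip 5pt

\section{Introduction}

Write $E(x;k,a)=\pi(x;k,a)-\pi(x)/\phi(k)$. By the theorem of Bombieri and Vinogradov, for each $A>0$ we have
\begin{equation}\label{eq:BV}
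\sum_{k\le x^{1/2}/(\log x)^{B}}\ \sup_{(a,k)=1}|E(x;k,a)|\ll_A\frac{x}{(\log x)^A}
\end{equation}
once $B$ is large enough in terms of $A$. Elliott and Halberstam \cite{EH} conjectured that the exponent $1/2$ can be replaced by any number less than $1$. Every known way of passing $1/2$ restricts the residue classes, the moduli, or both.

The estimates of Bombieri, Friedlander and Iwaniec \cite{BFI2,BFI3} and of Maynard \cite{May1} apply to all or most moduli, but the residue $a$ is fixed. Many sieve problems need much more uniformity. Zhang \cite{Zhang} obtained enough of it to prove that there are bounded gaps between primes, by restricting to smooth moduli. In the form given by Polymath \cite{Polymath}, the estimate reads
\begin{equation}\label{eq:Polymath}
\sup_{a\in\Z}\sum_{\substack{k\in\mathcal K\\ (k,a)=1}}|E(x;k,a)|\ll\frac{x}{(\log x)^A}.
\end{equation}
Here $\mathcal K$ consists of the square-free $k\le x^{1/2+\delta}$ with no prime factor above $x^\rho$, where $300\delta+180\rho<7$; in particular $\rho<0.039$. Smoothness can be relaxed to a suitable form of dense divisibility. Stadlmann \cite{St1} extended the range to $\delta<1/40$ for small $\rho$.

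Large prime factors are an obstacle in applications of \eqref{eq:Polymath}. For this reason Stadlmann \cite{St2} recently proved versions in which only a sizeable part of the modulus has to be smooth. In another direction, Maynard \cite[Theorem 1.2]{May3} proved \eqref{eq:Polymath}, with additional uniformity, for products $q_1q_2q_3$ in which $q_2<x^{1/20}$ and $q_3$ lies in a prescribed part of $[x^{1/20},x^{1/10}]$. None of these results covers, say, a modulus consisting of a prime near $x^{3/10}$, a prime near $x^{1/5}$ and one tiny prime.

Our first theorem shows that smoothness is not needed for \eqref{eq:Polymath}. Apart from a thin exceptional set, it is enough that no prime factor exceeds $x^{2/5}$.

\begin{thrm}[Moduli with large prime factors]\label{thrm:Main}
Let $A>0$ and $0<2\delta<\sigma\le 1/1000$. Let $\mathcal K=\mathcal K(x;\delta,\sigma)$ be the set of $k\le x^{1/2+\delta}$ such that
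\begin{enumerate}
\item[(i)] every prime factor of $k$ is at most $x^{2/5-4\sigma}$;
\item[(ii)] no prime factor of $k$ lies in $[x^{1/4-30\sigma},x^{1/4+30\sigma}]$;
\item[(iii)] some prime in $(x^{2\delta},x^{\sigma}]$ divides $k$ exactly once.
\end{enumerate}
Then
\[
\sup_{a\in\Z}\sum_{\substack{k\in\mathcal K\\ (k,a)=1}}\Bigl|\pi(x;k,a)-\frac{\pi(x)}{\phi(k)}\Bigr|\ll_{A,\delta}\frac{x}{(\log x)^A}.
\]
\end{thrm}

Conditions (ii) and (iii) remove few moduli when $\sigma$ and $\delta/\sigma$ are small.

\begin{crllry}[More than three quarters of all moduli]\label{crllry:Density}
Let $0<\delta\le10^{-6}$ and let $x$ be large in terms of $\delta$. Then \eqref{eq:Polymath} holds for a set $\mathcal K\subseteq[1,x^{1/2+\delta}]$ which contains all but $O(\delta^{1/2}x^{1/2+\delta})$ of the integers in this interval having no prime factor above $x^{2/5}$. Its size is
\[
\#\mathcal K=\Bigl(1-\log\frac54+O(\delta^{1/2})\Bigr)x^{1/2+\delta}.
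\]
\end{crllry}

Theorem \ref{thrm:Main} is a special case of a more uniform statement. For most suitable $d<x^{1/2-\eta}$, one can pass the square-root barrier inside \emph{every} reduced progression modulo $d$.

\begin{thrm}[Almost uniform equidistribution]\label{thrm:Uniform}
Let $A,\eta>0$ and $x^\eta\le S\le x^{1/1000}$. Let $\mathcal D$ be the set of $d\le x^{1/2-\eta}$ which have a divisor in $[x^{1/4}S^{26},\,x^{2/5}S^{-4}]$. Then
\[
\sum_{d\in\mathcal D}\ \sup_{(b,d)=1}\sum_{\substack{S<s\le 2S\\ s\text{ prime},\ s\nmid d}}\ \sup_{\substack{(a,ds)=1\\ a\equiv b\Mod{d}}}\Bigl|\pi(x;ds,a)-\frac{\pi(x)}{\phi(ds)}\Bigr|\ll_{A,\eta}\frac{x}{(\log x)^A}.
\]
\end{thrm}

The suprema are arranged as in \cite[Theorem 1.2]{May3}, with $s$ in the role of $q_3$. There $q_3>x^{1/20}$. Here, for moduli of size $x^{1/2+\delta}$, we may take $s$ of size $x^{\delta+\eta}$. So both the factorization hypothesis and the constraint on the residue classes are much milder.

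\begin{rmk}
We do not obtain \eqref{eq:BV} with an exponent above $1/2$. Moduli with a prime factor above $x^{2/5}$ are not treated, and the class modulo $d$ may not depend on $s$. Our values of $\delta$, which we have not optimized, are also smaller than those known for smooth moduli, and we claim no new bound for gaps between primes. The implied constants are ineffective because we use \eqref{eq:BV}.
\end{rmk}

\section{Outline}

After Heath-Brown's identity and a ternary divisor estimate from \cite{May3}, it remains to treat convolutions $\alpha*\beta$ of lengths $N\le M$, where $MN\approx x$ and $N$ is at least about $x^{2/5}$. Write $d=qt$, with $q\sim Q$ between $x^{1/4}$ and $N$, and $t\sim T$. Since $d<x^{1/2-\eta}$, the progression modulo $d$ is covered by \eqref{eq:BV}. We therefore want cancellation in
\[
\sum_{q\sim Q}\sum_{t\sim T}\ \sum_{mn\equiv b_{q,t}\Mod{qt}}\alpha_n\beta_m\,C_{q,t}(m,n),\qquad
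C_{q,t}(m,n)=\sum_{s\sim S}c_{q,t,s}\Bigl(\one_{mn\equiv a_{q,t,s}\Mod{s}}-\frac1s\Bigr).
\]
As in \cite{FI,Zhang,Polymath,May3}, we apply Cauchy--Schwarz in $q$ and $m$. This produces two moduli $qt_1$ and $qt_2$.

The usual next step is to complete the sum over $m$. That introduces about $QT^2/M\approx N/Q$ frequencies, and their number must be won back from exponential sums with $t_1$ and $t_2$ in the modulus. This is why one normally wants $t$ to be small or well factorable; for instance \cite[Propositions 5.1 and 5.3]{May3} need it below $x^{1/10}$. We must allow $t$ to be a prime near $x^{1/4}$. We shall not estimate any exponential sum modulo $t$.

\emph{Step 1: small matrices.} Cover the range of $m$ by grids $\{m+iqt_2+jqt_1\}$. On such a grid the congruence modulo $qt_1$ involves only $i$, and the congruence modulo $qt_2$ involves only $j$. Only about $V=x/(QT)^2$ rows and $V$ columns contribute, and $V$ is a small power of $x$. The sum over a grid is thus a bilinear form in a small matrix. We bound the norm of this matrix by counting four-cycles, which removes $\alpha$.

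\emph{Step 2: zero frequency.} Expanding the weights $C$ in additive characters writes the count of four-cycles as a short combination of terms $e(\kappa m)F_1(m)F_2(m)$, where $F_j$ has period $qt_j$. The terms with $\kappa\in\Z$ are small unless many points $(i,1/n)$ lie on a line modulo many primes $s$. A larger sieve argument excludes this.

\emph{Step 3: non-zero frequencies.} The functions $F_j$ are complicated, but they have an approximate symmetry. Once $\alpha$ has gone, the variable $n$ runs over an interval, and we may shift it by a small multiple of $t_j$. This fixes $m$ modulo $t_j$ and translates $\overline m$ modulo $q$. So $F_j$ has only about $x^{1/2}/N$ significant Fourier coefficients as a function of $\overline m\Mod q$. Now apply Poisson summation in $m$. Bessel's inequality modulo $t_1$ and $t_2$ deals with the sum over frequencies without loss. Weil's bound modulo $q$ then gives a saving as long as $x^{1/2}/N<Q^{1/2}$. For $Q>x^{1/4}$ this holds whenever $N>x^{3/8}$.

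Several ingredients have precedents. Bounding a matrix by its four-cycles is standard in the theory of quasi-random graphs \cite{CGW}, and it corresponds to the repeated use of Cauchy--Schwarz in \cite{May3}. Shifting by a factor of the modulus comes from the $q$-analogue of van der Corput's method \cite{HB1,GR}. The count of collinear triples in Step 2 is a two-dimensional form of Gallagher's larger sieve \cite{Gal}, in the spirit of Helfgott and Venkatesh \cite{HV}.

The exponent $2/5$ comes from products of five variables of size $x^{1/5}$. For these we must take $N=x^{2/5}$, and the first application of Cauchy--Schwarz requires $Q<N$.

\section{Notation}

The parameter $x$ is large, and implied constants may depend on $\eta$. We write $X\lle Y$, or $Y\gge X$, if $|X|\ll_\epsilon x^\epsilon Y$ for every $\epsilon>0$. The notation $n\sim N$ means $N<n\le2N$. The letters $p$ and $s$ denote primes, $\tau$ is the divisor function, and $e(u)=e^{2\pi iu}$. A bar over a residue denotes its inverse. We put $\widehat f(\omega)=\int f(u)e(-\omega u)\,du$. For a function $F$ on a finite set, $\|F\|^2$ is the mean value of $|F|^2$.

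We fix two non-negative smooth functions. The function $\psi$ is supported on $[1/2,5/2]$ and is at least $1$ on $[1,2]$. The Schwartz function $w$ is at least $1$ on $[-8,8]$, and $\widehat w$ is supported in $(-1/2,1/2)$.

For a finitely supported sequence $\gamma$ and reduced residues $a$, we define
\begin{align*}
E(\gamma;k,a)&=\sum_n\gamma(n)\Bigl(\one_{n\equiv a\Mod k}-\frac{\one_{(n,k)=1}}{\phi(k)}\Bigr),\\
\Delta(\gamma;d,s,a)&=\sum_{n\equiv a\Mod d}\gamma(n)\Bigl(\one_{n\equiv a\Mod s}-\frac{\one_{s\nmid n}}{s-1}\Bigr)\qquad(s\nmid d).
\end{align*}
The second quantity is $E(\gamma;ds,a)$ minus the average of $E(\gamma;ds,a')$ over the reduced classes $a'\equiv a\Mod d$. Hence
\begin{equation}\label{eq:DeltaE}
|\Delta(\gamma;d,s,a)|\le2\sup_{(a',ds)=1}|E(\gamma;ds,a')|.
\end{equation}
Finally, we set
\[
\Delta^*(\gamma;d)=\sup_{(b,d)=1}\sum_{\substack{s\sim S\\ s\nmid d}}\ \sup_{\substack{(a,ds)=1\\ a\equiv b\Mod d}}|\Delta(\gamma;d,s,a)|.
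\]

\section{Main Propositions}

The new input is the following estimate, which is proved in Section \ref{sec:TypeII}.

\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
Let $\eta>0$ and $S\ge x^\eta$. Let $M,N,Q,T\ge1$ satisfy $x\lle MN\lle x$, $N\le M$ and
\begin{equation}\label{eq:Hyp}
QT\lle x^{1/2-\eta},\qquad x^{1/4}S^{26}\lle Q\lle Nx^{-\eta},\qquad N\gge S^{35}(x/Q)^{1/2}.
\end{equation}
Let $\alpha_n,\beta_m\lle1$ be complex sequences supported on $n\sim N$ and $m\sim M$. Then
\[
\sum_{q\sim Q}\sum_{\substack{t\sim T\\ (t,q)=1}}\mu^2(t)\,\Delta^*(\alpha*\beta;qt)\lle x^{1-\eta/24}.
\]
\end{prpstn}

No Siegel--Walfisz condition is needed, and the only deep result used in the proof is Weil's bound for Kloosterman sums.

We also quote Maynard's estimate for three smooth variables \cite[Proposition 5.4]{May3}. As is noted there, $\delta$ need not be positive.

\begin{prpstn}[Maynard]\label{prpstn:Triple}
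Let $A>0$ and let $C$ be large in terms of $A$. Suppose that $QR=y^{1/2+\delta}$, $MN_1N_2N_3\asymp y$ and
\[
M<\frac{\min(Ry^{-4\delta},\,Q^{1/2}y^{-2\delta})}{(\log y)^C}.
\]
Let $\alpha$ be supported on $m\sim M$, with $|\alpha_m|\le\tau(m)^A$. For $i=1,2,3$ let $\psi_i$ be smooth and supported on $[1,2]$, with $\sup|\psi_i^{(j)}|\ll((j+1)\log y)^{Aj}$ for all $j\ge0$. Let $\gamma$ be the Dirichlet convolution of $\alpha$ and the three sequences $n\mapsto\psi_i(n/N_i)$. Then
\[
\sum_{q\sim Q}\sum_{r\sim R}\ \sup_{(a,qr)=1}|E(\gamma;qr,a)|\ll_A\frac{y}{(\log y)^A}.
\]
\end{prpstn}

\section{Preparatory lemmas}

\begin{lmm}[Decomposition of $\Lambda$]\label{lmm:Decomp}
Let $B\ge1$ be fixed, $\Theta=1+(\log x)^{-B}$ and $1\le z\le x$. Then $\Lambda\one_{[1,z]}$ is the sum of a function $\rho$ and a linear combination, with bounded coefficients, of $O((\log x)^{20B+20})$ convolutions $\gamma=\gamma_1*\dots*\gamma_\ell$ with $\ell\le20$. These have the following properties.
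\begin{enumerate}
\item We have $\rho(n)\ll\tau(n)^{20}\log x$, and $\rho$ is supported on two subintervals of $[1,x]$ of length $O(x/(\log x)^B)$.
\item Each $\gamma_i$ is $O(\log x)$ and is supported on $[N_i/\Theta,N_i\Theta]$ for some $N_i\ge1$. The product $y=N_1\cdots N_\ell$ lies in $[x/(\log x)^B,x]$.
\item If $N_i>x^{1/9}$, then $\gamma_i(n)$ equals $\psi_i(3n/2N_i)$ or $\psi_i(3n/2N_i)\log x$. Here $\psi_i$ is supported on $[1,2]$, has total variation $O(1)$, and satisfies $\sup|\psi_i^{(j)}|\ll((j+1)\log x)^{O_B(j)}$ for all $j\ge0$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\mu_0$ be the restriction of $\mu$ to $[1,x^{1/10}]$. Heath-Brown's identity \cite{HB2} says that on $[1,x]$
\[
\Lambda=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}{j}\,\mu_0^{*j}*1^{*(j-1)}*\log.
\]
Fix $\vartheta\ge0$ supported on $[-1,1]$ with $\sum_{\nu\in\Z}\vartheta(u-\nu)=1$ and $\sup|\vartheta^{(j)}|\le C^{j+1}j!^2$. Insert the partition of unity $1=\sum_{\nu\ge0}\vartheta(\log n/\log\Theta-\nu)$ in every variable, so that the scales $N_i$ are powers of $\Theta$. Keep the pieces with $x/(\log x)^B\le y\le z\Theta^{-20}$. They are supported in $[1,z]$ and satisfy (2) and (3). Let $\rho$ be the sum of the other pieces, restricted to $[1,z]$. It vanishes unless $n\le\Theta^{20}x/(\log x)^B$ or $z\Theta^{-40}\le n\le z$, which gives (1).
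\end{proof}

\begin{lmm}[Sizes of the factors]\label{lmm:Comb}
Let $1/3<\theta<2/5$, and let $N_1,\dots,N_\ell\ge1$ have product $y>1$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some $N_i$ is at least $y^{1-\theta}$.
\item[(b)] Some subproduct lies in $[y^\theta,y^{1/2}]$.
\item[(c)] Three of the $N_i$ exceed $y^{1/5}$, and the product of the others is at most $y^{1/10}$.
\end{enumerate}
\end{lmm}

\begin{proof}
By \cite[Lemma 3.1]{Polymath}, if (a) and (b) fail then there are three of the $N_i$ which are at least $y^{1-2\theta}$ and whose pairwise products are at least $y^{1-\theta}$. The product of these three is at least $y^{3(1-\theta)/2}>y^{9/10}$.
\end{proof}

\section{Proof of Theorem \ref{thrm:Uniform}}

\begin{proof}[Proof assuming Proposition \ref{prpstn:TypeII}]
An integer up to $x$ has $O(1)$ prime factors $s\sim S$, so each modulus $ds$ occurs $O(1)$ times. By \eqref{eq:BV} we may therefore remove from $\mathcal D$ those $d$ with $dS\le x^{1/2}/(\log x)^{B_0}$, for a suitable $B_0=B_0(A)$. From now on
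\begin{equation}\label{eq:Size}
x^{1/2}\lle ds\le 2x^{1/2}S.
\end{equation}
If $f$ is the indicator function of the primes up to $x$, then
\[
E(x;ds,a)=\Delta(f;d,s,a)+\frac{E(x;d,a)}{s-1}+O(1).
\]
The second term contributes acceptably by \eqref{eq:BV}, since $d\le x^{1/2-\eta}$.

A reduced class modulo $ds$ contains $\lle x^{1/3}$ proper prime powers up to $x$. For squares this follows from \eqref{eq:Size}, because $u^2\equiv a\Mod{ds}$ has $\lle1$ solutions. So, by partial summation, it suffices to show that
\begin{equation}\label{eq:LambdaGoal}
\sum_{d\in\mathcal D}\Delta^*(\Lambda\one_{[1,z]};d)\ll_A\frac{x}{(\log x)^A}
\end{equation}
uniformly for $z\le x$.

Apply Lemma \ref{lmm:Decomp}. By Shiu's theorem \cite{Shiu}, the sum of $|\rho|$ over a reduced class modulo $ds$ is $\ll x(\log x)^{O(1)-B}/\phi(ds)$. Thus $\rho$ contributes acceptably to \eqref{eq:LambdaGoal} if $B$ is large in terms of $A$. It remains to show that each convolution $\gamma$ contributes $O(x/(\log x)^{A'})$ for every $A'$. We use Lemma \ref{lmm:Comb}, with $\theta$ defined by $x^\theta=x^{2/5}S^{-2}$. For each $d\in\mathcal D$ fix a factorization $d=q_0t_0$ with $x^{1/4}S^{26}\le q_0\le x^{2/5}S^{-4}$.

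\emph{Case (a).} The long factor has total variation $O(\log x)$, so its sums over any two classes modulo $ds$ differ by $O(\log x)$. Summing trivially over the other variables gives $E(\gamma;ds,a)\lle x^{2/5}$. By \eqref{eq:DeltaE} the total is $\lle x^{9/10}S$.

\emph{Case (b).} We have $\gamma=\alpha*\beta$ with supports $n\sim N$ and $m\sim M$, where $x^{2/5}S^{-2}\lle N\le M$ and $MN\asymp y$. Trivially $\Delta^*(\gamma;d)\lle x/d$. Hence those $d$ whose square-full part exceeds $S$ contribute $\lle xS^{-1/2}$.

For the other $d$, move from $t_0$ to $q_0$ the full power of every prime whose square divides $d$. This gives $d=qt$ with $t$ square-free, $(q,t)=1$ and $x^{1/4}S^{26}\le q\le x^{2/5}S^{-3}$. Split into ranges $q\sim Q$ and $t\sim T$. Then $N/Q\gge S\ge x^\eta$. Since $S^{24}\le x^{1/40}$, we also have
\[
S^{35}(x/Q)^{1/2}\ll x^{3/8}S^{22}\le x^{2/5}S^{-2}\lle N.
\]
So \eqref{eq:Hyp} holds, and Proposition \ref{prpstn:TypeII} bounds the total by $x^{1-\eta/24+o(1)}$.

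\emph{Case (c).} The three long factors are smooth, by Lemma \ref{lmm:Decomp}(3). The convolution of the others is $O(\tau(m)^{20}\log x)$ and is supported on $m\sim M$ for some $M\le x^{1/10}$. Write $ds=q_0r$, and split into ranges $q_0\sim Q$ and $r\sim R$. If $QR=y^{1/2+\delta}$, then $1\lle y^\delta\lle S$ by \eqref{eq:Size}. Therefore
\[
Ry^{-4\delta}=\frac{y^{1/2-3\delta}}{Q}\gge x^{1/10}S,\qquad Q^{1/2}y^{-2\delta}\gge x^{1/8}.
\]
Proposition \ref{prpstn:Triple} now applies with an arbitrarily large value of $A$, and \eqref{eq:DeltaE} gives the required bound.
\end{proof}

\section{Proof of Theorem \ref{thrm:Main} and Corollary \ref{crllry:Density}}

\begin{proof}[Proof of Theorem \ref{thrm:Main}]
By \eqref{eq:BV} we need only consider $k>x^{1/2-\sigma}$. Write $k=ds$, where $s$ is a prime given by (iii). Then $s\nmid d$ and $x^{1/2-2\sigma}\le d\le x^{1/2-\delta}$. We claim that
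\begin{equation}\label{eq:Window}
d\text{ has a divisor in }[x^{1/4+26\sigma},x^{2/5-4\sigma}].
\end{equation}
If some prime factor of $d$ exceeds $x^{1/4+30\sigma}$, then that prime is such a divisor, by (i). Otherwise, by (ii), all prime factors of $d$ are below $x^{1/4-30\sigma}$. Then $d$ has a divisor $t\in[x^{1/10+4\sigma},x^{1/4-30\sigma}]$. Indeed, either a prime factor lies in this interval, or all prime factors are below $x^{1/10+4\sigma}$. In the second case, multiplying them together one at a time gives a divisor in $[x^{1/10+4\sigma},x^{1/5+8\sigma}]$, and $1/5+8\sigma<1/4-30\sigma$. The divisor $d/t$ now satisfies \eqref{eq:Window}.

Split into ranges $s\sim S$ with $x^{2\delta}\le S\le x^\sigma$. By \eqref{eq:Window}, each $d$ belongs to the set $\mathcal D$ of Theorem \ref{thrm:Uniform} with $\eta=\delta$. The result follows from that theorem, since the class $a\Mod d$ does not depend on $s$.
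\end{proof}

\begin{proof}[Proof of Corollary \ref{crllry:Density}]
Take $\sigma=\delta^{1/2}$ and $X=x^{1/2+\delta}$. By Mertens' theorem, $O(\sigma X)$ integers up to $X$ have a prime factor in $(x^{2/5-4\sigma},x^{2/5}]$ or fail (ii). By an upper bound sieve, $O(\delta X/\sigma)$ have no prime factor in $(x^{2\delta},x^\sigma]$. Only $O(Xx^{-2\delta})$ are divisible by the square of such a prime. This proves the first claim. For the second, the number of $k\le X$ with a prime factor above $x^{2/5}$ is
\[
\sum_{x^{2/5}<p\le X}\Bigl\lfloor\frac Xp\Bigr\rfloor=\Bigl(\log\frac54+O(\delta)\Bigr)X.\qedhere
\]
\end{proof}

\section{Further preparatory lemmas}

It remains to prove Proposition \ref{prpstn:TypeII}. The first lemma supplies the cancellation in Step 3 of the outline. It assumes nothing about how the functions depend on their second argument.

\begin{lmm}[Two moduli with a common factor]\label{lmm:Key}
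Let $r,t_1,t_2,W$ be pairwise coprime positive integers, and let $M\ge r\max(t_1,t_2)$. Let $\kappa\notin\Z$ satisfy $W\kappa\in\Z$. For $j=1,2$ let $\Phi_j:\Z/r\Z\times\Z/t_j\Z\to\mathbb C$, let $\lambda_j$ be coprime to $r$, let $D_j\ge1$ be an integer, and put
\[
\Phi_j^\flat(c,y)=\frac1{D_j}\sum_{0\le\nu<D_j}\Phi_j(c+\nu\lambda_j,y).
\]
Set $L=1+r/\min(D_1,D_2)$ and $H=Wrt_1t_2/M$. Then
\begin{multline*}
\frac1M\sum_{\substack{m\in\Z\\ (m,r)=1}}w\Bigl(\frac mM\Bigr)e(\kappa m)\Phi_1(\overline m,m)\Phi_2(\overline m,m)\\
\ll\tau(r)^2\Bigl(\frac{L(L+H)}{r}\Bigr)^{1/2}\|\Phi_1\|\|\Phi_2\|+\|\Phi_1-\Phi_1^\flat\|\|\Phi_2\|+\|\Phi_1\|\|\Phi_2-\Phi_2^\flat\|.
\end{multline*}
\end{lmm}

\begin{proof}
Put $k=rt_1t_2$. By Poisson summation modulo $k$ and the Chinese Remainder Theorem, the left side equals
\begin{equation}\label{eq:Poisson}
\sum_{h\in\Z}\widehat w\Bigl(\frac{M(h-\kappa k)}{k}\Bigr)\,\frac1r\sum_{\substack{c\Mod r\\ (c,r)=1}}e\Bigl(\frac{h\overline{t_1t_2c}}{r}\Bigr)f_{1,h}(c)f_{2,h}(c),
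\end{equation}
where
\[
f_{j,h}(c)=\frac1{t_j}\sum_{y\Mod{t_j}}\Phi_j(c,y)\,e\Bigl(\frac{hy\,\overline{(k/t_j)}}{t_j}\Bigr).
\]
Only those $h$ with $|h-\kappa k|<k/(2M)$ contribute, and we restrict to them. They lie in an open interval of length $k/M\le\min(t_1,t_2)$, so they are distinct modulo $t_1$ and modulo $t_2$. Bessel's inequality gives
\begin{equation}\label{eq:Bessel}
\sum_h\|f_{j,h}\|^2\le\|\Phi_j\|^2.
\end{equation}
Moreover $\kappa k\notin\Z$, since $(W,k)=1$. So $Wh-W\kappa k$ is a non-zero integer of absolute value at most $H$. It is divisible by $(h,r)$, and therefore
\begin{equation}\label{eq:gcd}
(h,r)\le H.
\end{equation}

By \eqref{eq:Bessel} and Cauchy--Schwarz, \eqref{eq:Poisson} is $O(\|\Phi_1\|\|\Phi_2\|)$ for arbitrary $\Phi_1,\Phi_2$. Also $\|\Phi_j^\flat\|\le\|\Phi_j\|$. Hence replacing both $\Phi_j$ by $\Phi_j^\flat$ costs only the last two terms of the stated bound.

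Write $f_{j,h}(c)=\sum_{\xi\Mod r}g_{j,h}(\xi)e(\xi c/r)$. The replacement multiplies $g_{j,h}(\xi)$ by
\[
u_j(\xi)=\frac1{D_j}\sum_{0\le\nu<D_j}e\Bigl(\frac{\nu\lambda_j\xi}{r}\Bigr).
\]
The average over $c$ in \eqref{eq:Poisson} thus becomes
\begin{equation}\label{eq:Bilinear}
\frac1r\sum_{\xi_1,\xi_2\Mod r}g_{1,h}(\xi_1)g_{2,h}(\xi_2)\,u_1(\xi_1)u_2(\xi_2)\,\mathrm{Kl}(\xi_1+\xi_2,h\overline{t_1t_2};r),
\end{equation}
where $\mathrm{Kl}(a,b;r)=\sum_{(c,r)=1}e((ac+b\overline c)/r)$. Weil's bound \cite[Corollary 11.12]{IK} states that $|\mathrm{Kl}(a,b;r)|^2\le\tau(r)^2(a,b,r)\,r$. By Cauchy--Schwarz and Parseval, the square of the absolute value of \eqref{eq:Bilinear} is at most
\begin{equation}\label{eq:HS}
\|f_{1,h}\|^2\|f_{2,h}\|^2\,\frac{\tau(r)^2}{r}\sum_{v\mid(h,r)}v\sum_{\substack{\xi_1,\xi_2\Mod r\\ \xi_1+\xi_2\equiv0\Mod v}}|u_1(\xi_1)|^2|u_2(\xi_2)|^2.
\end{equation}
We have $u_j(\xi)\ll(1+D_j\operatorname{dist}(\lambda_j\xi/r,\Z))^{-1}$. As $\xi$ runs over a class modulo $v$, the points $\lambda_j\xi/r$ are $v/r$-separated modulo $1$. So the sum of $|u_j|^2$ over such a class is $O(1+L/v)$. By \eqref{eq:gcd}, the sum over $v$ in \eqref{eq:HS} is therefore
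\[
\ll\sum_{v\mid(h,r)}vL\Bigl(1+\frac Lv\Bigr)\le\tau(r)L(L+H).
\]
Take square roots, and sum over $h$ using \eqref{eq:Bessel}.
\end{proof}

The next two lemmas are for Step 2. In both, $\cS$ is a set of primes $s\sim S$, where $S\ge x^\eta$, and $P$ is their product.

\begin{lmm}[Mean value of eight weights]\label{lmm:Eight}
For $1\le\ell\le8$ let $\cS_\ell\subseteq\cS$ and
\[
f_\ell(z)=\sum_{s\in\cS_\ell}c_{\ell,s}\Bigl(\one_{z\equiv\xi_{\ell,s}\Mod s}-\frac1s\Bigr),\qquad|c_{\ell,s}|\le1.
\]
Then
\[
\frac1P\sum_{z\Mod P}\ \prod_{\ell=1}^8f_\ell(z)\ll\frac1S+\frac1S\sum_{\ell=2}^8\#\{s\in\cS_1\cap\cS_\ell:\ \xi_{1,s}\equiv\xi_{\ell,s}\Mod s\}.
\]
\end{lmm}

\begin{proof}
Expand the product, and group the indices $\ell$ into blocks according to the prime chosen. By the Chinese Remainder Theorem the mean value factors over the blocks. A block of size one has mean zero. A larger block has mean $O(1/S)$, so it contributes $O(1)$ after summing over its prime. Consider the block containing $1$, and let $\ell\neq1$ be another of its members. If $\xi_{1,s}\not\equiv\xi_{\ell,s}$, then the product of these two factors is $O(1/S)$ on two classes modulo $s$ and $O(1/S^2)$ elsewhere. In that case the block has mean $O(1/S^2)$. Summing over $s$ gives the result.
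\end{proof}

\begin{lmm}[Reciprocals on a line]\label{lmm:Lines}
Let $\cV$ be a set of $I$ pairs of integers $(i,n)$ with $0\le i\le x$ and $1\le n\le x$. Suppose that any value of $i$, and any value of $n$, occurs in at most $U$ pairs, where $U\ge1$. For $s\in\cS$ let $u_s,v_s$ be integers, and put
\[
k_s=\#\{(i,n)\in\cV:\ s\nmid n,\ \ \overline n\equiv u_si+v_s\Mod s\}.
\]
Then $\sum_{s\in\cS}k_s\lle S^{2/3}I+SU$.
\end{lmm}

\begin{proof}
Associate to $(i,n)$ the point $(i,1/n)\in\mathbb R^2$. We first show that any line contains $\lle U$ of these points. This is clear for a vertical line. If $(i,1/n)$ lies on the line through $(i_1,1/n_1)$ and $(i_2,1/n_2)$, where $i_1\ne i_2$, then
\[
(i_2-i_1)n_1n_2=n\bigl((i_2-i_1)n_2+(i-i_1)(n_1-n_2)\bigr).
\]
So $n$ divides a fixed non-zero integer of size at most $x^3$, and the claim follows from the divisor bound.

Fix $\epsilon>0$. Of the $k_s^3$ ordered triples of points counted by $k_s$, at most $O_\epsilon(x^\epsilon Uk_s^2)$ are collinear. Hence either $k_s\ll_\epsilon x^\epsilon U$, or at least half of the triples are not collinear.

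For a triple which is not collinear, the determinant with rows $(1,in,n)$ is a non-zero integer of size $O(x^3)$. It is divisible by every $s$ for which all three points are counted by $k_s$, because then $1\equiv u_s\,in+v_s\,n\Mod s$ in each row. There are $O(1)$ such primes. So the sum of $k_s^3$ over primes of the second kind is $O(I^3)$. H\"older's inequality completes the proof.
\end{proof}

\section{The Type II estimate}\label{sec:TypeII}

In this section we assume the hypotheses of Proposition \ref{prpstn:TypeII}. Since $x$ is large, we have $4QT\le M$ and $Q\le N$. Put
\[
J=\Bigl\lceil\frac{M}{QT}\Bigr\rceil,\qquad V=\frac{JN}{QT}.
\]
By \eqref{eq:Hyp} and the bound $M\gge x^{1/2}$,
\begin{equation}\label{eq:JV}
\frac1J+\frac1V+\frac QN\lle x^{-\eta}.
\end{equation}

We work with the following data. Let $\cS$ be a set of primes $s\sim S$, with product $P$. Let $q\sim Q$ be coprime to $P$, and let $\cT$ be the set of square-free $t\sim T$ coprime to $qP$. For $t\in\cT$ let $b_t$ be coprime to $qt$, and let
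\[
C_t(z,n)=\sum_{\substack{s\in\cS\\ s\nmid n}}c_{t,s}\Bigl(\one_{z\equiv a_{t,s}\overline n\Mod s}-\frac1s\Bigr),
\]
where $|c_{t,s}|\le1$ and $s\nmid a_{t,s}$. Define
\[
G_t(m)=\sum_{\substack{n\sim N\\ mn\equiv b_t\Mod{qt}}}\alpha_nC_t(m,n),\qquad
\mathscr B=\sum_{t_1,t_2\in\cT}\Bigl|\sum_m\psi\Bigl(\frac mM\Bigr)G_{t_1}(m)\overline{G_{t_2}(m)}\Bigr|.
\]

\begin{lmm}[First Cauchy]\label{lmm:Cauchy}
Proposition \ref{prpstn:TypeII} holds if, uniformly in the above data,
\begin{equation}\label{eq:BGoal}
\mathscr B\lle x^{-\eta/12}\frac{MN^2}{Q^2}.
\end{equation}
\end{lmm}

\begin{proof}
Choose residue classes attaining all the suprema in the proposition. This leaves a sum of non-negative terms indexed by $(q,t,s)$, with $s\nmid qt$. Put each prime $s\sim S$ into $\cS$ independently with probability $1/2$. At most $1/\eta$ of these primes divide $qt$, so the probability that $s\in\cS$ and $(qt,P)=1$ is at least $2^{-1-1/\eta}$. At the cost of a constant factor, we may therefore fix $\cS$ and impose these two conditions.

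Remove the absolute values by inserting unimodular coefficients. Next replace $\one_{s\nmid mn}/(s-1)$ by $\one_{s\nmid n}/s$ in the definition of $\Delta$. For given $m,n$, the sum over $s$ changes by
\[
\ll\sum_{s\sim S}\Bigl(\frac1{s^2}+\frac{\one_{s\mid m}}{s}\Bigr)\ll\frac1S,
\]
so the total error is $\lle x/S$. We are left with $\sum_q\sum_m\beta_m\sum_{t\in\cT}G_t(m)$, where the data depend on $q$. Apply Cauchy--Schwarz in $q$ and $m$, and insert the majorant $\psi(m/M)$. The square of this sum is then $\lle Q^2M\max_q\mathscr B$, which is $\lle x^{2-\eta/12}$ by \eqref{eq:BGoal}.
\end{proof}

We now define the rows and columns of our matrices. It is convenient to extend inversion to all residues. For $t\in\cT$ write $\Z/qt\Z=\Z/q\Z\times\prod_{p\mid t}\Z/p\Z$. Let $\iota$ act on each factor by inverting the units and fixing the non-units. Then $\iota$ is an involution, and it commutes with reduction modulo $qv$ and modulo $v$ for every $v\mid t$. For $(b,qt)=1$ we have
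\begin{equation}\label{eq:iota}
mn\equiv b\Mod{qt}\quad\Longleftrightarrow\quad(n,qt)=1\ \text{ and }\ n\equiv b\,\iota(m)\Mod{qt}.
\end{equation}

Given $t_1,t_2\in\cT$, we abbreviate $b_{t_j},C_{t_j},a_{t_j,s}$ to $b_j,C_j,a_{j,s}$, and put
\[
g=(t_1,t_2),\qquad r=qg,\qquad t_j'=t_j/g.
\]
The integers $r,t_1',t_2',P$ are pairwise coprime. For $m\in\Z$ and an interval $\cI$, let
\begin{align*}
\cV_1(m;\cI)&=\{(i,n):\ 0\le i<J,\ n\in\cI,\ n\equiv b_1\iota(m+iqt_2)\Mod{qt_1}\},\\
\cV_2(m;\cI)&=\{(j,n):\ 0\le j<J,\ n\in\cI,\ n\equiv b_2\iota(m+jqt_1)\Mod{qt_2}\}.
\end{align*}
We omit $\cI$ when it is $(N,2N]$, and write $I_j=I_j(m)=\#\cV_j(m)$. The set $\cV_j(m;\cI)$ depends only on $m$ modulo $qt_j$, and norms below are taken over this period. Since $qt_j\le M$, Poisson summation shows that for any function $F$ of period $qt_j$,
\begin{equation}\label{eq:Periodic}
\frac1M\sum_{m\in\Z}w\Bigl(\frac mM\Bigr)F(m)=\frac{\widehat w(0)}{qt_j}\sum_{m\Mod{qt_j}}F(m).
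\end{equation}
For a function $F$ of $t_1,t_2,m$ we write
\[
\Av F=\frac1{MT^2}\sum_{t_1,t_2\in\cT}\ \sum_{\substack{m\in\Z\\ (m,r)=1}}w\Bigl(\frac mM\Bigr)F.
\]

\begin{lmm}[Numbers of rows and columns]\label{lmm:Sizes}
For all $t_1,t_2$, the mean value of $I_j$ over a period is $O(V)$. If $\cI$ has length $Y$ with $1\le Y\le N$, then
\begin{equation}\label{eq:Second}
\frac1{T^2}\sum_{t_1,t_2\in\cT}\|\#\cV_j(\,\cdot\,;\cI)\|^2\lle V^2\frac YN.
\end{equation}
In particular $\Av\,I_1I_2\lle V^2$.
\end{lmm}

\begin{proof}
By symmetry we may take $j=1$. A pair $(i,n)$ with $0\le i<J$ and $n\in\cI$ lies in $\cV_1(m;\cI)$ exactly when
\begin{equation}\label{eq:Member}
m+iqt_2\equiv\iota(\overline{b_1}n)\Mod{qt_1}.
\end{equation}
This holds for exactly one class $m$, so $I_1$ has mean $O(JN/(qt_1))=O(V)$.

For \eqref{eq:Second}, fix $t_1$. Condition \eqref{eq:Member} depends only on $t_2$ modulo $t_1$, so by positivity we may let $t_2$ run over all classes modulo $t_1$. Take two pairs $(i,n)$ and $(i',n')$, and let $v=(i-i',t_1)$. The two congruences \eqref{eq:Member} are compatible only if $n\equiv n'\Mod{qv}$. In that case they have $v$ solutions $(m,t_2)$ in $\Z/qt_1\Z\times\Z/t_1\Z$. The sum of $v$ over $0\le i,i'<J$ is $\lle JT+J^2$. So the left side of \eqref{eq:Second} is
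\[
\ll\max_{t_1}\frac1{QT^2}\sum_{0\le i,i'<J}vY\Bigl(1+\frac{Y}{Qv}\Bigr)
\lle\frac{JY}{QT}+\frac{J^2Y}{QT^2}+\frac{J^2Y^2}{Q^2T^2}
=V^2\frac YN\Bigl(\frac1V+\frac QN+\frac YN\Bigr).
\]
This proves \eqref{eq:Second}. The last claim follows from $2I_1I_2\le I_1^2+I_2^2$ and \eqref{eq:Periodic}.
\end{proof}

For integers $m$ and $z$, define a matrix $K=K_{m,z}$ with rows $\bu=(i,n_1)\in\cV_1(m)$ and columns $\bv=(j,n_2)\in\cV_2(m)$ by
\[
K(\bu,\bv)=C_1(z+iqt_2+jqt_1,n_1)\,\overline{C_2(z+iqt_2+jqt_1,n_2)}.
\]
Its normalized count of four-cycles is
\begin{equation}\label{eq:Fdef}
\mathscr F(m,z)=\frac{\tr((KK^*)^2)}{I_1I_2}=\frac1{I_1I_2}\sum_{\bu,\bu'}\sum_{\bv,\bv'}K(\bu,\bv)\overline{K(\bu',\bv)}K(\bu',\bv')\overline{K(\bu,\bv')}.
\end{equation}
We set $\mathscr F(m,z)=0$ if $I_1I_2=0$. Note that $\mathscr F\ge0$.

\begin{lmm}[Reduction to four-cycles]\label{lmm:Cycles}
We have
\[
\mathscr B\lle\frac{MN^2}{Q^2}\Bigl(\frac{\Av\,\mathscr F(m,m)}{V^2}\Bigr)^{1/4}.
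\]
\end{lmm}

\begin{proof}
In the inner sum of $\mathscr B$, replace $m$ by $m+iqt_2+jqt_1$ and average over $0\le i,j<J$. The congruence modulo $qt_1$ does not involve $j$, and the congruence modulo $qt_2$ does not involve $i$. By \eqref{eq:iota} the inner sum becomes
\[
\frac1{J^2}\sum_m\sum_{\substack{\bu\in\cV_1(m)\\ (n_1,qt_1)=1}}\ \sum_{\substack{\bv\in\cV_2(m)\\ (n_2,qt_2)=1}}\psi\Bigl(\frac{m+iqt_2+jqt_1}{M}\Bigr)\alpha_{n_1}\overline{\alpha_{n_2}}\,K_{m,m}(\bu,\bv).
\]
Both shifts are multiples of $r$ and lie in $[0,4M]$. So only those $m$ with $(m,r)=1$ and $|m|\le8M$ contribute.

For each such $m$, Fourier inversion for $\psi$ separates $i$ from $j$ at a bounded cost. The sum over $\bu,\bv$ is therefore $\lle(I_1I_2)^{1/2}\|K_{m,m}\|_{\mathrm{op}}$. Since $\|K\|_{\mathrm{op}}^4\le\tr((KK^*)^2)$, H\"older's inequality gives
\[
\mathscr B\lle\frac{MT^2}{J^2}\,\Av\bigl((I_1I_2)^{3/4}\mathscr F(m,m)^{1/4}\bigr)\le\frac{MT^2}{J^2}(\Av\,I_1I_2)^{3/4}\bigl(\Av\,\mathscr F(m,m)\bigr)^{1/4}.
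\]
Now use Lemma \ref{lmm:Sizes} and $TV/J=N/Q$.
\end{proof}

The function $\mathscr F(m,z)$ has period $P$ in $z$. Let $\mathscr F_0(m)$ be its mean value over $z\Mod P$.

\begin{lmm}[Zero frequency]\label{lmm:Zero}
We have $\Av\,\mathscr F_0(m)\lle x^{-\eta/3}V^2$.
\end{lmm}

\begin{proof}
Fix $t_1,t_2,m$ with $I_1I_2\neq0$, and put
\[
U=1+\frac{N}{QT}+\frac{Jg}{T}.
\]
For $(i,n)\in\cV_1(m)$, the value of $i$ determines $n$ modulo $qt_1$. By \eqref{eq:Member}, the value of $n$ determines $i$ modulo $t_1'$. So any value of either coordinate occurs at most $U$ times in $\cV_1(m)$. The same is true for $\cV_2(m)$.

Each summand of \eqref{eq:Fdef} is a product of eight functions of $z$ of the kind in Lemma \ref{lmm:Eight}. The two factors of $K(\bu,\bv)$ have the residue classes
\begin{equation}\label{eq:Classes}
a_{1,s}\overline{n_1}-iqt_2-jqt_1\qquad\text{and}\qquad a_{2,s}\overline{n_2}-iqt_2-jqt_1\pmod s,
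\end{equation}
and similarly for the other three entries. Take $f_1$ to be the factor $C_1$ of $K(\bu,\bv)$. For each of the other seven factors, we count the tuples $(\bu,\bu',\bv,\bv',s)$ for which its class agrees with that of $f_1$.

Consider first the factor $C_1$ of $K(\bu,\bv')$, where $\bv'=(j',n_2')$. Since $s\nmid qt_1$, agreement means that $s\mid j-j'$. If $j\ne j'$ this holds for $O(1)$ primes $s$, and there are at most $UI_2$ pairs $\bv,\bv'$ with $j=j'$. So the number of tuples is $O(I_1^2I_2^2+SUI_1^2I_2)$.

For any of the remaining six factors, fix $\bu',\bv,\bv'$. By \eqref{eq:Classes}, the class of this factor does not involve $n_1$ and is an affine function of $i$. Since $s\nmid a_{1,s}$, agreement means that $\overline{n_1}\equiv u_si+v_s\Mod s$ for some $u_s,v_s$ independent of $\bu$. By Lemma \ref{lmm:Lines} there are $\lle S^{2/3}I_1+SU$ choices of $(\bu,s)$. So the number of tuples is $\lle I_1I_2^2(S^{2/3}I_1+SU)$.

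Lemma \ref{lmm:Eight} now gives
\[
\mathscr F_0(m)\lle S^{-1/3}I_1I_2+U(I_1+I_2).
\]
The sum of $g$ over $t_1,t_2\sim T$ is $\lle T^2$. Hence \eqref{eq:Periodic} and Lemma \ref{lmm:Sizes} show that
\[
\Av\,\mathscr F_0(m)\lle S^{-1/3}V^2+V\Bigl(1+\frac N{QT}+\frac JT\Bigr)=V^2\Bigl(S^{-1/3}+\frac1V+\frac1J+\frac QN\Bigr).
\]
The lemma follows from \eqref{eq:JV} and $S\ge x^\eta$.
\end{proof}

\begin{lmm}[Non-zero frequencies]\label{lmm:NonZero}
We have $\Av\bigl(\mathscr F(m,m)-\mathscr F_0(m)\bigr)\lle V^2/S$.
\end{lmm}

\begin{proof}
Fix $t_1,t_2$. In each of the eight factors in \eqref{eq:Fdef}, insert the expansion
\[
C_t(z,n)=\sum_{s\in\cS}\frac{c_{t,s}}{s}\sum_{h=1}^{s-1}\one_{s\nmid n}\,e\Bigl(\frac{h(z-a_{t,s}\overline n)}{s}\Bigr).
\]
The characters separate $z$, the rows and the columns. Thus $\mathscr F(m,z)$ is a linear combination of terms
\[
e(\kappa z)F_1(m)F_2(m),\qquad F_j(m)=\frac1{I_j(m)}\sum_{\bu,\bu'\in\cV_j(m)}\omega_j(\bu,\bu'),
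\]
where $F_j(m)=0$ if $I_j(m)=0$. The coefficients are independent of $m$ and $z$, and their absolute values sum to at most $S^8$.

For a given term, let $W\le(2S)^8$ be the least common multiple of the eight primes chosen. Then $W\kappa\in\Z$. The function $\omega_j$ is bounded by $1$, is independent of $m$, and depends on the second coordinates of $\bu,\bu'$ only modulo $W$. In particular $|F_j|\le I_j$. The terms with $\kappa\in\Z$ add up to $\mathscr F_0(m)$. We fix a term with $\kappa\notin\Z$ and apply Lemma \ref{lmm:Key}, with the moduli $r,t_1',t_2'$.

Define $\Phi_j(c,y)=F_j(m)$, where $m\equiv\iota(c)\Mod r$ and $m\equiv y\Mod{t_j'}$. This change of variables is a bijection, so it preserves norms. For $(m,r)=1$ we have $F_j(m)=\Phi_j(\overline m,m)$. Put
\[
Y=\frac{N}{S^{18}},\qquad D_j=\Bigl\lfloor\frac{Y}{t_j'W}\Bigr\rfloor,\qquad\lambda_j\equiv\overline{b_j}\,t_j'W\Mod r.
\]
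By \eqref{eq:Hyp} we have $N/T\gge S^{35}Q^{1/2}$, so $D_j\ge1$ and $Y\ge1$. Let
\[
I_j^\partial(m)=\#\cV_j\bigl(m;(N-Y,N]\bigr)+\#\cV_j\bigl(m;(2N-Y,2N]\bigr).
\]
We claim that
\begin{equation}\label{eq:Invariance}
\|\Phi_j-\Phi_j^\flat\|\le3\|I_j^\partial\|.
\end{equation}

By symmetry we may take $j=1$. Since $r\mid qt_2$, in the coordinates $(c,y)$ the congruence defining $\cV_1$ reads
\[
n\equiv b_1c\Mod r,\qquad n\equiv b_1\iota(y+iqt_2)\Mod{t_1'}.
\]
Let $0\le\nu<D_1$ and $\ell=\nu t_1'W\le Y$. The map $(i,n)\mapsto(i,n-\ell)$ is a bijection from the set attached to $(c+\nu\lambda_1,y)$ and the interval $(N,2N]$ onto the set attached to $(c,y)$ and the interval $(N-\ell,2N-\ell]$. It does not change the values of $\omega_1$. Therefore, if $m$ corresponds to $(c,y)$, we obtain $\Phi_1(c+\nu\lambda_1,y)$ from $\Phi_1(c,y)$ by adding or removing at most $I_1^\partial(m)$ elements of $\cV_1(m)$.

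Adding one element to a set $\cV$ of size $I$ changes $(\#\cV)^{-1}\sum_{\bu,\bu'\in\cV}\omega_1(\bu,\bu')$ by at most
\[
\frac{I}{I+1}+\frac{2I+1}{I+1}\le3.
\]
This proves \eqref{eq:Invariance}.

It remains to check the sizes of $L$ and $H$ in Lemma \ref{lmm:Key}. Using $rt_j'=qt_j$, $QT\le x^{1/2}$ and $N\lle x^{1/2}$, we find that
\[
L\ll1+\frac{S^{26}QT}{N}\lle\frac{S^{26}x^{1/2}}{N},\qquad H\ll\frac{S^8QT^2}{M}\lle\frac{S^8N}{Q}.
\]
Since $r\ge Q$, the hypotheses \eqref{eq:Hyp} give
\[
\frac{L(L+H)}{r}\lle\frac{S^{52}x}{N^2Q}+\frac{S^{34}x^{1/2}}{Q^2}\lle S^{-18}.
\]
So Lemma \ref{lmm:Key} and \eqref{eq:Invariance} yield
\[
\frac1M\sum_{(m,r)=1}w\Bigl(\frac mM\Bigr)e(\kappa m)F_1(m)F_2(m)\lle S^{-9}\|I_1\|\|I_2\|+\|I_1^\partial\|\|I_2\|+\|I_1\|\|I_2^\partial\|.
\]
The right side is the same for all terms, so summing over them costs a factor of at most $S^8$. Finally, sum over $t_1,t_2$ and divide by $T^2$. By Cauchy--Schwarz and \eqref{eq:Second}, the result is
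\[
\lle S^8\bigl(S^{-9}+(Y/N)^{1/2}\bigr)V^2\ll\frac{V^2}{S}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeII}]
Lemmas \ref{lmm:Zero} and \ref{lmm:NonZero} give $\Av\,\mathscr F(m,m)\lle x^{-\eta/3}V^2$. By Lemma \ref{lmm:Cycles} this implies \eqref{eq:BGoal}, and Lemma \ref{lmm:Cauchy} completes the proof.
\end{proof}

\end{document}
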